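\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{oss}[thm]{Remark}
\newtheorem*{Not}{Notation}
\numberwithin{equation}{section}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\bo{\bar\omega}
\newcommand\bT{\mathbb T}
\newcommand\bR{\mathbb R}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cX{\mathcal X}
\newcommand\sI{\mathsf I}
\newcommand\pt{\partial_\theta}
\newcommand\nl[1]{\|#1\|_{L^1}}
\newcommand\Leb{\operatorname{Leb}}
\newcommand\dv{\operatorname{div}}
\newcommand\gap{\operatorname{gap}_\ve}

\begin{document}
\title[Sharp statistical properties]{Sharp statistical properties of fast-slow partially hyperbolic systems}
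\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider $\cC^4$ maps $(x,\theta)\mapsto(f(x,\theta),\theta+\ve\omega(x,\theta))$ of the two-torus, with $f(\cdot,\theta)$ expanding and $\omega(\cdot,\theta)$ never cohomologous to a constant. For small $\ve$, every physical measure is exponentially mixing and its density has $H^1$ norm $\cO(\ve^{-3/4})$. The exponent is optimal, and this answers a question of Castorrini and Liverani. If the averaged vector field has no degenerate zeros, we also find the size of the spectral gap. It is asymptotic to an explicit multiple of $\ve^2$ when there is no sink and of $\ve$ when there is one, and it is exponentially small when there are several. Nothing is assumed on the central Lyapunov exponent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Rates of mixing are poorly understood for partially hyperbolic systems whose central direction is almost neutral. A basic test case is the family
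\begin{equation}\label{eq:map}
F_\ve(x,\theta)=(f(x,\theta),\theta+\ve\omega(x,\theta)),
\end{equation}
where $f$ expands the first variable and $\ve$ is small. For times of order $\ve^{-1}$ the slow variable behaves like a small random perturbation of an averaged equation $\dot\theta=\bo(\theta)$, see \cite{Ki,DL2,DLPV}. The question is how much of this picture survives for all times.

De Simoi and Liverani \cite{DL1} treated the case in which $\bo$ has non-degenerate zeros and the central direction is mostly contracting at every sink. For one sink they obtained decay of correlations at rate $c\ve/\ln\ve^{-1}$, and left open whether the logarithm is needed. For several communicating sinks they obtained the rate $e^{-C/\ve}$. De Simoi, Fernando and Fleming-V\'azquez \cite{DFF} reached the rate $c\ve/\ln\ve^{-1}$ for one mostly expanding sink, under a further cohomological condition, and they expect the optimal rate to be $c\ve$. Neither paper covers a sink that is neutral on average, or the case in which $\bo$ has no zeros.

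Castorrini and Liverani \cite{CL} studied the transfer operator, with no condition on the central exponent. They proved that $F_\ve$ has finitely many physical measures, that those which are mixing mix exponentially, and that the densities have $H^1$ norm $\cO(\ve^{-\beta})$ for each $\beta>13/2$ \cite[Theorems 3.3 and 3.4]{CL}. They posed the problem of reaching some $\beta<1$, as a way to further spectral information \cite[Remark 4.9]{CL}. The part of their theory that concerns a fixed map has been developed further in \cite{Ts2,CF}.

Here we show that the correct exponent is $\beta=3/4$ and that all the physical measures are mixing. We then estimate the spectral gap in each of the three generic situations: no sink, one sink, several sinks. In the second, we prove the expected rate $c\ve$ and find the best $c$. In the third, we show that the gap is exponentially small but do not find the exact exponential rate.

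The proof uses two scales. In the variable $z=\theta/\ve$, the map is locally close to a skew product over an expanding map. Tsujii's criterion \cite{Ts2} then gives a Lasota--Yorke inequality, which is uniform in $\ve$ if local Sobolev norms are summed in $\ell^1$. To pass from the scale $\ve$ to the scale $\sqrt\ve$, we combine Lindeberg's replacement method, the correctors of averaging theory and a renewal inequality. The outcome is a local limit theorem in total variation.

\textbf{Plan of the paper.} Section \ref{sec:sys} describes the systems. Section \ref{sec:main} states the results on physical measures and Section \ref{sec:tr} those on transfer operators. After the preliminaries of Section \ref{sec:pre}, we prove the Lasota--Yorke inequality in Section \ref{sec:LY}, the local limit theorem in Section \ref{sec:LLT} and the regularity estimates in Section \ref{sec:reg}. Sections \ref{sec:zeros} and \ref{sec:rot} deal with averaged fields with and without zeros.

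\begin{Not}
The letters $C,c$ denote positive constants independent of $\ve$, which may change from line to line. The symbol $o(1)$ refers to $\ve\to0$, and $\cO(\ve^\infty)$ means $\cO(\ve^k)$ for every $k$. We write $\langle y\rangle=\sqrt{1+y^2}$. The centred Gaussian density of variance $V$ is $\gamma_V$, and $\gamma=\gamma_1$.
\end{Not}

\section{Fast-slow systems}\label{sec:sys}
Let $r\ge4$, let $f\in\cC^r(\bT^2,\bT)$ satisfy $\partial_xf\ge\lambda>1$, and let $\omega\in\cC^r(\bT^2,\bR)$. Put $f_\theta=f(\cdot,\theta)$ and $\omega_\theta=\omega(\cdot,\theta)$. Throughout the paper $F_\ve$ is given by \eqref{eq:map} and we assume:

\smallskip
({\bf H}) for no $\theta\in\bT$ is $\omega_\theta=\Phi\circ f_\theta-\Phi+c$ with $\Phi$ continuous and $c\in\bR$.
\smallskip

\noindent In the language of \cite{CL}, $\omega$ is not $x$-constant. The other requirements made there, $\lambda>2$ and a bound on $\pt f$, will not be needed.

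Let $h_*(\cdot,\theta)$ be the invariant probability density of $f_\theta$, and set
\[
\bo=\int\omega h_*\,dx,\qquad\hat\omega=\omega-\bo,\qquad
\sigma^2=\int\hat\omega^2h_*\,dx+2\sum_{n\ge1}\int\hat\omega\cdot\hat\omega\circ F_0^n\,h_*\,dx .
\]
The functions $\bo,\sigma^2$ of $\theta$ are $\cC^2$ by Lemma \ref{lem:fibre}, and it is classical that ({\bf H}) is equivalent to $\sigma^2>0$. The averaged trajectory $\bar\theta(t,\theta)$ and the variance $\Sigma(t,\theta)$ solve
\begin{equation}\label{eq:ode}
\dot{\bar\theta}=\bo(\bar\theta),\quad\bar\theta(0)=\theta;\qquad
\dot\Sigma=2\bo'(\bar\theta)\Sigma+\sigma^2(\bar\theta),\quad\Sigma(0)=0 .
\end{equation}
A zero $\theta_j$ of $\bo$ is a \emph{sink} if $a_j:=\bo'(\theta_j)<0$ and a \emph{source} if $a_j>0$. We call $\bo$ \emph{non-degenerate} if each of its zeros is a sink or a source. In that case $N\ge0$ is the number of sinks and, if $N\geq1$, $a=\min_j|a_j|$.

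A sink $\theta_*$ is \emph{accessible} if every other sink is joined to $\theta_*$ by a closed oriented arc with the following property. At each $\theta$ in the arc, some $f_\theta$-invariant probability gives $\omega_\theta$ a non-zero average whose sign is that of the orientation. This is a variant of condition (A3) in \cite{DL1}.

Finally, we write $\sI u(\theta)=\int u(x,\theta)\,dx$ and $Pu=h_*\sI u$.

\section{Main results}\label{sec:main}
An invariant probability is \emph{physical} if its basin, the set of points whose empirical measures converge to it, has positive Lebesgue measure. The first theorem makes no assumption on $\bo$, except in its last sentence.

\begin{thm}\label{thm:A}
For small $\ve$, the map $F_\ve$ has finitely many physical measures, and their basins cover almost all of $\bT^2$. Each of them is exponentially mixing for H\"older observables and has a density $h\in H^{r-1}(\bT^2)$, with
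\begin{gather*}
\|h\|_{H^s}\le C\ve^{-\frac s2-\frac14}\quad(s=0,\dots,r-3),\qquad\|h\|_{L^\infty}\le C\ve^{-\frac12},\\
\nl{h-Ph}\le C\sqrt\ve,\qquad\operatorname{dist}_{W_1}(h\Leb,Ph\Leb)\le C\ve .
\end{gather*}
If $\bo$ is non-degenerate and $N\ge1$, then also $\|h\|_{H^s}\ge c\,\ve^{-\frac s2-\frac14}$.
\end{thm}

Here $W_1$ is the Wasserstein distance, for which \cite{CL} gives $\ve(\ln\ve)^2$. Let $\cL=\cL_\ve$ be the transfer operator of $F_\ve$, so that $\int\vf\,\cL u=\int\vf\circ F_\ve\,u$. Define $\gap$ by letting $e^{-\gap}$ be the spectral radius of $\cL$ on $\{u\in H^1:\int u=0\}$.

\begin{thm}\label{thm:B}
Let $\bo$ be non-degenerate and $\ve$ small.
\begin{itemize}
\item[(a)] If $N=0$, there is a unique physical measure $h\Leb$, and
\[
\gap=(\Lambda+o(1))\ve^2,\qquad\Lambda=\frac{2\pi^2}{\tau^3}\int_\bT\frac{\sigma^2}{|\bo|^3},\qquad\tau=\int_\bT\frac1{|\bo|}.
\]
For each $\kappa<\Lambda$ and all small $\ve$, $\nl{\cL^nA-h\int A}\le C_\kappa e^{-\kappa\ve^2n}\|A\|_{H^1}$ for every $n$.
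\item[(b)] If $N=1$, there is a unique physical measure $\mu_\ve$, and $\gap=(a+o(1))\ve$. For each $\kappa<a$, all small $\ve$, all $n$ and $\mathfrak m\in\{\Leb,\mu_\ve\}$,
\begin{equation}\label{eq:doc}
|\mathfrak m(A\cdot B\circ F_\ve^n)-\mathfrak m(A)\mu_\ve(B)|\le C_\kappa\|A\|_{\cC^1}\|B\|_{\cC^1}e^{-\kappa\ve n}.
\end{equation}
\item[(c)] If $N\ge2$, there are at most $N$ physical measures and $\gap\le e^{-c/\ve}$. If some sink is accessible, the physical measure is unique and $\gap\ge e^{-C/\ve}$.
\end{itemize}
\end{thm}

\begin{oss}
Testing on an eigenfunction shows that \eqref{eq:doc} fails for $\kappa>a$. For $B\in L^\infty$, the proof gives \eqref{eq:doc} with an extra factor $\ve^{-1/2}$. Together with the trivial bound, this recovers the rate $c\ve/\ln\ve^{-1}$ of \cite{DFF}. In that class of observables the logarithm is necessary. Indeed, $\mu_\ve$ is concentrated at distance $\cO(\sqrt\ve)$ from the sink (Lemma \ref{lem:cluster}), while $\cL^n1\le Ce^{C\ve n}$ because $\cL h_*\le(1+C\ve)h_*$.
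\end{oss}

\section{Transfer operators}\label{sec:tr}
Put $D=\ve\pt$ and, for an integer $s\geq 1$,
\[
\|u\|_s=\int_\bT\Big(\sum_{i+k\le s}\frac1\ve\int_{\bT\times[\theta,\theta+\ve]}|\partial_x^iD^ku|^2\Big)^{1/2}d\theta .
\]
Then $\nl u\le\|u\|_s\le\|u\|_{H^s}\le C\ve^{-s-\frac12}\|u\|_s$.

\begin{thm}\label{thm:LY}
There are $\rho<1$ and $C$ such that, for small $\ve$, $1\le s\le r-1$ and $n\ge0$,
\[
\|\cL^nu\|_s\le C\rho^n\|u\|_s+C\nl u .
\]
\end{thm}

Let $g(t,\theta_0;\cdot)$ be the density, modulo one, of the normal law with mean $\bar\theta(t,\theta_0)$ and variance $\ve\Sigma(t,\theta_0)$. Define
\[
\cG_nu(x,\theta)=h_*(x,\theta)\int\sI u(\theta_0)\,g(\ve n,\theta_0;\theta)\,d\theta_0 .
\]
\begin{thm}\label{thm:LLT}
For each $T>0$, small $\ve$ and $1\le n\le T/\ve$, we have $\nl{\cL^nu-\cG_nu}\le C_Tn^{-1/2}\|u\|_1$.
\end{thm}
The local limit theorem of \cite{DL2} starts from a standard pair and estimates the probability that $\theta$ falls in an interval of size $\ve$. Theorem \ref{thm:LLT} starts from a density and controls the whole law of $(x,\theta)$, which is what allows us to iterate it.

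\begin{thm}\label{thm:eig}
Let $K>0$ and let $\ve$ be small. If $u\in H^1$, $\nl u=1$ and $\cL u=\nu u$ with $|\nu|\ge e^{-K\ve}$, then for $s\le r-3$ and $i+k\le r-3$,
\[
\|u\|_{H^s}\le C_K\ve^{-\frac s2-\frac14},\qquad\|\partial_x^i\pt^ku\|_{L^\infty}\le C_K\ve^{-\frac{k+1}2}.
\]
\end{thm}
For all eigenvalues with $|\nu|\ge\sqrt\rho$, Theorem \ref{thm:LY} alone gives $\|u\|_{H^1}\le C\ve^{-3/2}$.

\begin{thm}\label{thm:res}
Let $\bo$ be non-degenerate, with $N\ge1$. List, with repetitions, the numbers $m|a_j|$, where $m\ge0$ for a sink and $m\ge1$ for a source. Let $K>0$ be outside the list. For small $\ve$, the eigenvalues of $\cL$ on $H^1$ with $|\nu|>e^{-K\ve}$, counted with algebraic multiplicity, are in bijection with the entries $\mu<K$, and $\nu=e^{-\ve(\mu+o(1))}$.
\end{thm}
The entries are, up to sign, the Pollicott--Ruelle resonances of the averaged flow \cite{DR}.

\section{Preliminary estimates}\label{sec:pre}
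\subsection{The fast dynamics}
The transfer operator $\cL_0$ of $F_0$ acts on each fibre separately. Set
\[
\cX^k=\{u:u,\partial_xu\in\cC^k(\bT^2)\},\qquad[u]_j=\int\|u(\cdot,\theta)\|_{H^j(\bT)}d\theta\le\|u\|_j,\qquad\cR=\sum_{n\ge0}\cL_0^n(1-P).
\]
Thus $\sI\cR=0$ and $(1-\cL_0)\cR=\cR(1-\cL_0)=1-P$.

\begin{lem}\label{lem:fibre}
We have $h_*\in\cX^{r-2}$, and $\cR$ is bounded on $\cX^k$ for $k\le r-2$ and in the norms $[\cdot]_1,[\cdot]_2$. Moreover $\pt\cR=\cR\pt+\cR'$, where $\cR'$ acts on each fibre separately and $[\cR'u]_1\le C[u]_2$.
\end{lem}
\begin{proof}
The transfer operators of the maps $f_\theta$ have a uniform spectral gap on $\cC^j(\bT)$ and $H^j(\bT)$ for $1\le j\le r-1$ (see \cite{Ba} for background). With $b=\pt f/\partial_xf$ we have $\pt\cL_0u=\cL_0(\pt u-\partial_x(bu))$. Hence
\[
\pt^j\cL_0u=\cL_0\Big(\pt^ju+\partial_x\sum_{i<j}Q_{ij}\pt^iu\Big),
\]
where $Q_{ij}$ is a differential operator in $x$ of order $j-i-1$. Let $u\in\cX^k$ with $\sI u=0$. By induction on $j\le k$, the function $\pt^j\cL_0^nu$ is exponentially small in $\cC^{k+1-j}(\bT)$, uniformly in $\theta$. Since $h_*=1+\sum_n\cL_0^n(\cL_01-1)$, the first sentence follows. Differentiating $(1-\cL_0)\cR u=(1-P)u$ gives $\cR'u=-\cR(\pt h_*\,\sI u+\cL_0\partial_x(b\,\cR u))$.
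\end{proof}

Differentiating $\int\vf\circ F_\ve\,u$ in $\ve$, we find
\begin{equation}\label{eq:deps}
\partial_\ve^m\cL_\ve u=(-\pt)^m\cL_\ve(\omega^mu).
\end{equation}
In particular $\cL u=\cL_0u+\cO(\ve)$ for $u\in\cC^1$, and $\cL u=\cL_0u-\ve\pt\cL_0(\omega u)+\cO(\ve^2)$ for $u\in\cC^2$. We will use the correctors
\begin{equation}\label{eq:corr}
h_1=-\cR\cL_0(\omega h_*),\quad h_2=\cR\big(\bo h_1-\cL_0(\omega h_1)+\tfrac12\cL_0(\omega^2h_*)\big),\quad h_3=-\cR\pt\cL_0(\omega h_*).
\end{equation}
They are $\cC^1$ and $\sI h_i=0$. By the definition of $\sigma^2$,
\begin{equation}\label{eq:GK}
\sI(\omega^2h_*)-2\,\sI(\omega h_1)=\bo^2+\sigma^2 .
\end{equation}

The next lemma is a crude form of the large deviation bounds in \cite{Ki,DL2}. We write $\theta_n$ for the slow coordinate of $F_\ve^n(x,\theta)$.
\begin{lem}\label{lem:LD}
For $0<\delta\le1$, the set where $\max_{n\le T/\ve}|\theta_n-\bar\theta(\ve n,\theta)|>\delta$ has Lebesgue measure at most $C_T\ve^{-1}e^{-c_T\delta^2/\ve}$.
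\end{lem}
\begin{proof}
For small $|t|$, the function $\phi=h_*-th_1$ is bounded below and $\cL(e^{t\hat\omega}\phi)=\phi+\cO(t^2+\ve)$. So $S_n=\sum_{k<n}\hat\omega\circ F_\ve^k$ satisfies $\int e^{tS_n}\le Ce^{Cn(t^2+\ve)}$. Taking $t=\pm c\delta$ gives $\Leb\{\ve|S_n|>\delta\}\le Ce^{-c\delta^2/\ve}$. By Gronwall's inequality, $|\theta_n-\bar\theta(\ve n,\theta)|\le C\ve(1+\max_{k\le n}|S_k|)$, and a union bound concludes.
\end{proof}

\subsection{Rescaling}
On the cylinder $\bT\times\bR$ consider
\[
G_{\ve,\theta}(x,z)=\big(f(x,\theta+\ve z),\,z+\omega(x,\theta+\ve z)\big),\qquad\ve\ge0,\ \theta\in\bT .
\]
The map $G_{\ve,0}$ is the lift of $F_\ve$ in the variable $z=\theta/\ve$. After rescaling densities, $D=\partial_z$ and $\|u\|_s=\int\|u\|_{H^s(\bT\times[t,t+1])}dt$. We keep the notations $\cL$ and $\cG_n$ on the cylinder, and $\dv$ is the divergence in $(x,z)$.

An \emph{atom at $z_0$} is a function supported in $|z-z_0|\le1$. Using a partition of unity, any $u$ is a sum of atoms $u_i$ with $\sum|u_i|=|u|$ and $\sum\|u_i\|_s\le C\|u\|_s$. Atoms lift to the cylinder. Periodization commutes with $\cL$ and $\cG_n$ and does not increase our norms. It therefore suffices to prove Theorems \ref{thm:LY} and \ref{thm:LLT} on the cylinder. Note also that a translation by $z_0$ conjugates $G_{\ve,0}$ to $G_{\ve,\ve z_0}$.

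\section{A uniform Lasota--Yorke inequality}\label{sec:LY}
\subsection{A local estimate}
For a covering map $G$ of the cylinder, set
\[
B(G)=\sup_q\sup_{|\zeta|=1}\sum_{p\in G^{-1}q}|\det d_pG|^{-1}\,|(d_pG)^t\zeta|^{-2s}.
\]
The following estimate is due to Tsujii \cite{Ts2}. We include a proof since we need finite smoothness and uniform constants.

\begin{lem}\label{lem:loc}
If $G$ is an iterate of $G_{\ve,\theta}$ and $1\le s\le r-1$, its transfer operator satisfies
\[
\|\nabla^s\cL_Gu\|_{L^2}^2\le2B(G)\|\nabla^su\|^2_{L^2}+C\|u\|^2_{H^{s-1}},
\]
where $C$ depends on the order of the iterate but not on $\ve,\theta$.
\end{lem}
\begin{proof}
Take a partition of unity $\sum\psi_\beta^2=1$, with bounded overlap, subordinate to balls of radius $\delta$. Fix $\beta$. Let $\mathfrak h_i$ be the inverse branches on the corresponding ball, $A_i$ the differential of $G$ at the $\mathfrak h_i$-image of the centre, and $J_i=\det A_i$. Then $\psi_\beta\cL_Gu=\sum v_i$, with $v_i=\psi_\beta\cdot(u/\det dG)\circ\mathfrak h_i$. By the Cauchy--Schwarz inequality,
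\[
|\zeta|^{2s}\Big|\sum_i\hat v_i(\zeta)\Big|^2\le B(G)\sum_iJ_i|A_i^t\zeta|^{2s}|\hat v_i(\zeta)|^2 .
\]
So Plancherel's theorem gives $\|\nabla^s(\psi_\beta\cL_Gu)\|_{L^2}^2\le B(G)\sum_iJ_i\|(A_i^t\nabla)^sv_i\|^2_{L^2}$. Up to terms with fewer than $s$ derivatives of $u$,
\[
(A_i^t\nabla)^sv_i=J_i^{-1}\psi_\beta\,\big(\nabla^su+\cO(\delta)|\nabla^su|\big)\circ\mathfrak h_i ,\qquad\nabla^s(\psi_\beta\cL_Gu)=\psi_\beta\nabla^s\cL_Gu .
\]
Change variables, sum over $i$ and $\beta$, and take $\delta$ small.
\end{proof}

\subsection{Transversality}
Arguments of the following kind appear in \cite{Ts1,BE} and \cite[Section 10]{CL}.
\begin{lem}\label{lem:trans}
For no $\theta$ does $f_\theta'\cdot S\circ f_\theta=S+\omega_\theta'$ have a continuous real solution $S$. Moreover $\sup_\theta B(G_{0,\theta}^n)\le Ce^{-cn}$.
\end{lem}
\begin{proof}
We drop the index $\theta$. Integrating the equation gives $\deg f\cdot\int S=\int S$, so $S=\Phi'$ for a periodic $\Phi$. Then $\omega-\Phi\circ f+\Phi$ is constant, against ({\bf H}).

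Put $S_n=(\sum_{k<n}\omega\circ f^k)'/(f^n)'$. Then
\begin{equation}\label{eq:S}
|S_n|\le K:=\frac{\|\partial_x\omega\|_\infty}{\lambda-1},\qquad S_{n+m}=S_n\circ f^m+\frac{S_m}{(f^n)'\circ f^m}.
\end{equation}
Hence the diameter of $S_n(f^{-n}x)$ converges uniformly to a continuous function $\Delta(x,\theta)$. If $\Delta(x,\theta)=0$, then by \eqref{eq:S} $\Delta$ vanishes at all the preimages of $x$, which are dense, and so on the whole fibre. In that case $S_n(f^{-n}x)$ shrinks to a point $S(x)$, and $S$ is a continuous solution of the equation. Therefore $\min\Delta>0$.

Pulled back from $x$ to $y\in f^{-n}x$, the covector $(t,1)$ becomes $(t_n,1)$, with $t_n=(f^n)'(y)(t+S_n(y))$. Since $\min\Delta>0$, there is $n_0$ such that, for all $x,\theta,t$, some branch has $|t_{n_0}|\ge2K+1$. Once $|t_k|\ge2K+1$, we have $|t_{k+l}|\ge\lambda^l|t_k|/2$ for all $l$. So $\langle t\rangle/\langle t_n\rangle\le C$ on every branch, and $\langle t\rangle/\langle t_n\rangle\le C\lambda^{-n/2}$ if $|t_k|\ge2K+1$ for some $k\le n/2$.

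The weights $h_*(y)/(h_*(x)(f^n)'(y))$ are the path probabilities of a Markov chain, and they are comparable to $1/(f^n)'(y)$. In each block of $n_0$ steps, the threshold $2K+1$ is reached with conditional probability at least $c$. The branches that do not reach it by time $n/2$ thus have total weight at most $Ce^{-cn}$. The covector $(1,0)$ is a limit of the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LY}]
Let $\cL$ be the transfer operator of any $G_{\ve,\theta}$. For an atom $u$, the function $\cL^nu$ is supported in a strip of width $Cn$, so $\|\cL^nu\|_s\le C\sqrt n\|\cL^nu\|_{H^s}$. Also $\|u\|_{H^{s-1}}\le\delta\|u\|_{H^s}+C_\delta\nl u$ for each $\delta>0$. For fixed $n$, $B(G^n_{\ve,\theta})$ is uniformly close to its values at $\ve=0$. Lemmata \ref{lem:loc} and \ref{lem:trans}, summed over atoms, now give
\[
\|\cL^nu\|_s\le C\sqrt n\,e^{-cn}\|u\|_s+C_n\nl u\qquad(\ve\le\ve_n).
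\]
Fix $n$ so that the first coefficient is at most $1/2$ and iterate, using that $\cL$ contracts $L^1$.
\end{proof}

\subsection{Loss of memory}
\begin{lem}\label{lem:exact}
Let $\mathcal K$ be a relatively compact subset of $L^1(\bT\times\bR)$, bounded for $\|\cdot\|_1$, whose elements have zero integral. For each $\delta>0$ there are $n_0,\ve_0$ such that $\|\cL_{G_{\ve,\theta}}^{n_0}w\|_1\le\delta$ for all $w\in\mathcal K$, $\theta\in\bT$ and $\ve\le\ve_0$.
\end{lem}
\begin{proof}
First let $\cL=\cL_{G_{0,\theta}}$. We show that $\nl{\cL^nw}\to0$ if $w\in L^1$ and $\int w=0$. This is an exactness theorem of the type proved in \cite{Gu}.

The Fourier transform in $z$ turns $\cL$ into the operators $L_\xi v=\cL_{f_\theta}(e^{-i\xi\omega_\theta}v)$. On $\cC^1(\bT)$ they are power bounded, with essential spectral radius at most $\lambda^{-1}$. Suppose that $\xi\ne0$ and $L_\xi v=e^{i\vartheta}v$, $v\neq0$. Then $\phi=v/h_*$ has constant modulus and $e^{-i\xi\omega_\theta}\phi=e^{i\vartheta}\phi\circ f_\theta$. So $S=i\phi'/(\xi\phi)$ solves the equation excluded by Lemma \ref{lem:trans}. Hence $L_\xi$ has spectral radius less than one for $\xi\ne0$.

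If $w=v(x)\psi(z)$ with $v\in\cC^1$ and $\hat\psi\in\cC^\infty_c(\bR\setminus\{0\})$, Plancherel's theorem gives $\nl{\cL^nw}\le C\|\langle z\rangle\cL^nw\|_{L^2}\to0$. These functions span a dense subspace of $\{w\in L^1:\int w\,dz=0\text{ a.e.}\}$. For general $w$ with zero integral, the distance of $\cL^mw$ from this space is at most $\nl{\cL^m_{f_\theta}\int w\,dz}$, which tends to zero. The claim follows.

Now $\nl{\cL^n_{G_{\ve,\theta}}w}$ is continuous in $(\ve,\theta,w)$ and non-increasing in $n$. By Dini's theorem it is uniformly small on $\{0\}\times\bT\times\overline{\mathcal K}$ for a large $n$, and hence also for small $\ve$. Theorem \ref{thm:LY} turns this into the stated bound after a further fixed number of steps.
\end{proof}

\section{The local limit theorem}\label{sec:LLT}
We work on the cylinder, with times at most $T/\ve$. Constants may depend on $T$.

\subsection{Gaussian kernels}
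The kernel of $\cG_n$ is $h_*g_n^w$. Here $g_n^w$ is the Gaussian with mean $\ve^{-1}\bar\theta(\ve n,\ve w)$ and variance $\ve^{-1}\Sigma(\ve n,\ve w)\asymp n$. The first two $w$-derivatives of the mean are $\cO(1)$ and $\cO(\ve)$, and the $w$-derivative of the variance is $\cO(\ve n)$. Both change by $\cO(1)$ in one time step. Hence
\begin{gather}
\nl{g_n^w-g_{n'}^{w'}}\le Cn^{-1/2}(|w-w'|+|n-n'|),\label{eq:G1}\\
\nl{g_n^w-g_n^{w'}-(w-w')\Gamma}\le C\big(n^{-1}|w-w'|^2+\ve|w-w'|\big),\label{eq:G2}
\end{gather}
where $\Gamma$ depends only on $n,w'$ and $\nl\Gamma\le Cn^{-1/2}$.

Let $E_n=\cL^n-\cG_n$ and $A_n=\sup\{\nl{E_nu}:\|u\|_1\le1\}\le2$. In $l$ steps the coordinate $z$ moves by at most $Cl$. So \eqref{eq:G1} gives, for $l\le n/2$,
\begin{equation}\label{eq:restart}
\nl{E_nu}\le A_{n-l}\|\cL^lu\|_1+Cl\,n^{-1/2}\nl u .
\end{equation}

\subsection{The error in one step}
Fix $z_0$ and $1\le m\le\ve^{-1}$. Let $Z_k=\ve^{-1}\bar\theta(\ve k,\ve z_0)$. Let $\ve V_k$ be the solution at time $\ve k$ of the equation for $\Sigma$ in \eqref{eq:ode}, with initial value $\ve m$ instead of $0$. Then $V_k\asymp k+m$. Put
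\[
g^k=\gamma_{V_k}(\cdot-Z_k),\qquad Jg=h_*g+h_1Dg+h_2D^2g+\ve h_3g,\qquad e_k=\cL Jg^k-Jg^{k+1}.
\]
\begin{lem}\label{lem:step}
With constants independent of $m$,
\[
|e_k|\le CV_k^{-2}e^{-|z-Z_k|/\sqrt{V_k}},\qquad\|e_k\|_1\le C,\qquad\int e_k=0,\qquad\int ze_k=\cO(\ve).
\]
\end{lem}
\begin{proof}
Write $g=g^k$, $\tilde g=g^{k+1}$, $Z=Z_k$, $V=V_k$ and $g_i=D^ig$. Let $\approx$ denote equality up to $\cO(V^{-2}e^{-|z-Z|/\sqrt V})$. Since $\ve V\le C$, the terms $g_3$, $\ve g_1$, $\ve g_2$, $\ve^2g$, $\ve(z-Z)g_2$, $\ve^2(z-Z)g$ and $\ve^2(z-Z)^2g_1$ are all $\approx0$.

A preimage $p$ of $(x,z)$ has second coordinate $z-\omega(p)$. For bounded $u$, Taylor's formula therefore gives $\cL(ug)\approx g\cL u-g_1\cL(\omega u)+\frac12g_2\cL(\omega^2u)$, and similarly for $g_1,g_2$ in place of $g$. By \eqref{eq:deps},
\begin{align*}
\cL Jg\approx{}&h_*g+\ve g\,[\cL_0h_3-\pt\cL_0(\omega h_*)]+g_1[\cL_0h_1-\cL_0(\omega h_*)]\\
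&+g_2[\cL_0h_2-\cL_0(\omega h_1)+\tfrac12\cL_0(\omega^2h_*)].
\end{align*}
In one step, $Z$ increases by $\bo+\cO(\ve)$ and $V$ by $\sigma^2+2\ve\bo'V+\cO(\ve)$, with coefficients evaluated at $\ve Z$. Use $\partial_V\gamma_V=\frac12\gamma_V''$ and $Vg_2=-g-(z-Z)g_1$. With coefficients now evaluated at $\ve z$, we find
\[
\tilde g\approx g-\bo g_1-\ve\bo'g+\tfrac12(\bo^2+\sigma^2)g_2,\qquad D\tilde g\approx g_1-\bo g_2,\qquad D^2\tilde g\approx g_2 .
\]
By \eqref{eq:corr} and \eqref{eq:GK}, the coefficients of $g,\ve g,g_1,g_2$ in $\cL Jg$ and in $J\tilde g$ agree. This is the first bound. The second holds because $\|Jg\|_1\le C$, and the third because $\sI Jg=g$. Finally $\int ze_k=Z_k-Z_{k+1}+\int\omega Jg$. Integrating by parts the terms with $h_1$ and $h_2$ gives $\int\omega Jg=\bo(\ve Z)+\cO(\ve)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LLT}}
Let $u$ be an atom at $z_0$ with $\|u\|_1\le1$, and write $u=(\int u)Jg^0+w$. For fixed $m$, once $z_0$ is translated to $0$, the functions $w$ form a set as in Lemma \ref{lem:exact}. Let $n_0$ correspond to $\delta$, and put $A_n^*=\max_{n/4\le j<n}A_j$. For $n\ge2n_0$, \eqref{eq:restart} gives
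\[
\nl{E_nw}\le\delta A_n^*+Cn_0n^{-1/2}.
\]
Next,
\[
E_nJg^0=(Jg^n-\cG_nJg^0)+\sum_{k=0}^{n-1}\cL^{n-1-k}e_k .
\]
Both $Jg^n$ and $\cG_nJg^0$ are within $C_mn^{-1/2}$ of $h_*g_n^{z_0}$ in $L^1$. Since $\nl{e_k}\le CV_k^{-3/2}$, the terms with $k\ge n/4$ contribute at most $Cn^{-1/2}$.

For $k<n/4$ put $j=n-1-k$ and split $\cL^j=\cG_j+E_j$. By Lemma \ref{lem:step} and \eqref{eq:G2} with $w'=Z_k$,
\[
\nl{\cG_je_k}\le C\big(\ve n^{-1/2}+n^{-1}V_k^{-1/2}+\ve V_k^{-1}\big).
\]
The sum of these bounds is at most $Cn^{-1/2}$, because $\ve\le T/n$. Choose $l_k\le C\ln(k+m+1)$ so that $\rho^{l_k}\le V_k^{-3/2}$. Theorem \ref{thm:LY} gives $\|\cL^{l_k}e_k\|_1\le CV_k^{-3/2}$. If $n$ is large in terms of $m$, then $l_k\le n/4$, and \eqref{eq:restart} yields
\[
\nl{E_je_k}\le CV_k^{-3/2}\big(A_n^*+l_kn^{-1/2}\big).
\]
Summing over $k$ and then over atoms, we obtain
\[
A_n\le C(\delta+m^{-1/2})A_n^*+C_{m,n_0}\,n^{-1/2}\qquad\text{for }n\ge n_1(m,n_0),
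\]
with $C$ independent of $m$ and $\delta$. Fix $m$ and $\delta$ so that the first coefficient is at most $1/4$. Then $\sqrt nA_n\le\frac12\max_{j<n}\sqrt jA_j+C$, and $\sqrt nA_n$ is bounded by induction. The argument requires $\ve\le\ve_0(T)$. For larger $\ve$ the time $n$ is bounded and the theorem is trivial.\qed

\section{Regularity of the eigenfunctions}\label{sec:reg}
Let $n_\ve=\lceil1/\ve\rceil$. Theorem \ref{thm:LLT} and \eqref{eq:G1} imply
\begin{equation}\label{eq:aper}
\nl{\cL^{n_\ve+1}u-\cL^{n_\ve}u}\le C\sqrt\ve\,\|u\|_1 .
\end{equation}
For a vector field $X=(X_1,X_2)$ we have $\sI\dv X=D\sI X_2$, so they also imply $\nl{\cL^j\dv X}\le Cj^{-1/2}\|X\|_2$ for $1\le j\le n_\ve$. Applying Theorem \ref{thm:LY} to the second half of the iterates,
\begin{equation}\label{eq:grad}
\|\cL^j\dv X\|_s\le Cj^{-1/2}\|X\|_{s+1}\qquad(1\le j\le n_\ve,\ 1\le s\le r-1).
\end{equation}

\begin{prop}\label{prop:smooth}
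For $0\le k\le r-2$ and $n\ge kn_\ve$, we have $\|D^k\cL^nu\|_{r-1-k}\le C\ve^{k/2}\|u\|_{r-1}$.
\end{prop}
\begin{proof}
The pull-back of the vector field $\partial_z$ by $G_{\ve,0}$ is $\partial_z+\ve Y$, where the components of $Y$, as functions of $(x,\theta)$, are bounded in $\cC^{r-1}$. Hence
\begin{equation}\label{eq:comm}
D\cL v=\cL\big(Dv+\ve\dv(Yv)\big).
\end{equation}
It follows that $D^k\cL v=\cL(D^kv+\dv X_k(v))$, where
\[
X_0=0,\qquad X_k=DX_{k-1}+\ve Y(D^{k-1}v+\dv X_{k-1}).
\]
By induction, $X_k(v)$ is a sum of terms $\ve^{k-j}\phi\,\partial_x^iD^jv$ with $i+j\le k-1$ and $\phi$ bounded in $\cC^{r-k}(\bT^2)$.

Let $\|u\|_{r-1}=1$ and $u_n=\cL^nu$. The case $k=0$ is Theorem \ref{thm:LY}. If the claim holds below $k$, then for $n\ge(k-1)n_\ve$
\[
\|X_k(u_n)\|_{r-k}\le C\sum_{j<k}\ve^{k-j}\ve^{j/2}\le C\ve^{(k+1)/2}.
\]
Apply \eqref{eq:grad}, with $s=r-1-k$, to each term of
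\[
D^ku_{n+n_\ve}=\cL^{n_\ve}D(D^{k-1}u_n)+\sum_{j=1}^{n_\ve}\cL^j\dv X_k(u_{n+n_\ve-j}).
\]
The total is at most $C\ve^{1/2}\ve^{(k-1)/2}+C\ve^{-1/2}\ve^{(k+1)/2}$.
\end{proof}

By Theorem \ref{thm:LY} and Hennion's theorem \cite{He}, $\cL$ is power bounded on $H^s$, $1\le s\le r-1$, with essential spectral radius at most $\rho$. The spectral projectors of eigenvalues with $|\nu|>\rho$ have finite rank and agree on the dense subspace $H^{r-1}$. So the generalized eigenspaces do not depend on $s$.

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Theorem \ref{thm:LY} gives $\|u\|_{r-1}\le C$. Since $|\nu|^{-kn_\ve}\le C_K$, Proposition \ref{prop:smooth} gives
\[
\int\|\partial_x^i\pt^ku(\cdot,\theta)\|_{L^2(\bT)}\,d\theta\le C_K\ve^{-k/2}\qquad(k\le r-2,\ i+k\le r-1).
\]
Using this for $k$ and $k+1$,
\[
\sup_\theta\|\partial_x^i\pt^ku(\cdot,\theta)\|_{L^2(\bT)}\le C_K\ve^{-(k+1)/2}\qquad(k\le r-3,\ i+k\le r-2).
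\]
The product of the two estimates bounds $\|\partial_x^i\pt^ku\|^2_{L^2}$ by $C_K\ve^{-k-1/2}$. The second estimate and the embedding $H^1(\bT)\subset L^\infty$ give the uniform bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, except the lower bound]
Quasi-compactness and positivity have the following standard consequences, see \cite{Ba} or \cite[Sections 4 and 10.5]{CL}. The peripheral spectrum is a finite union of finite groups, without Jordan blocks. There are finitely many ergodic absolutely continuous invariant probabilities, and their densities span the eigenspace of $1$. Their basins cover almost every point, so they are exactly the physical measures.

By \eqref{eq:aper}, every peripheral eigenvalue satisfies $|\nu-1|\le C\sqrt\ve$. Hence the groups are trivial, and $\cL^n$ converges exponentially fast on $H^1$. For a physical density $h$ and $A\in\cC^1$, the limit of $\cL^n(Ah)$ is invariant and dominated by a multiple of $h$, so it equals $h\int Ah$. This is exponential mixing, and it extends to H\"older observables by mollification.

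The upper bounds on the norms of $h$ are in Theorem \ref{thm:eig}. Also $(1-P)h=(1-P)E_{n_\ve}h=\cO(\sqrt\ve)$ in $L^1$. Finally, by \eqref{eq:deps},
\begin{equation}\label{eq:U}
(\cL-\cL_0)v=-DU(v),\qquad U(v)=\int_0^1\cL_{t\ve}(\omega v)\,dt,\qquad\|U(v)\|_2\le C\|v\|_2 .
\end{equation}
Thus $h-Ph=\cR(\cL-\cL_0)h=-\ve\pt\cR U(h)+\ve\cR'U(h)$. By Lemma \ref{lem:fibre}, its integral against a $1$-Lipschitz function is $\cO(\ve)$.
\end{proof}

\section{Averaged fields with zeros}\label{sec:zeros}
In this section $\bo$ is non-degenerate and $N\ge1$.

\subsection{A finite rank approximation}
Fix a non-integer $p>0$, on which constants may depend. Let $d_-$ and $d_+$ be the distances of $\theta$ from the set of sinks and from the set of sources. Define
\[
W=\Big(\frac{d_-+\sqrt\ve}{d_++\sqrt\ve}\Big)^p,\qquad\|u\|_W=\nl{Wu},\qquad\|u\|_*=\|u\|_W+\ve^p\|u\|_1 .
\]
Then $c\ve^{p/2}\le W\le C\ve^{-p/2}$ and
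\begin{equation}\label{eq:W1}
W(\theta')\le W(\theta)(1+|\theta-\theta'|/\sqrt\ve)^{2p}.
\end{equation}
Consider an orbit of the averaged flow from a source $\theta_i$ to a sink $\theta_j$, passing through the midpoint of the arc at time $0$. Along it, $\ln(d_-/d_+)$ equals $-a_it+\cO(1)$ for $t\le0$ and $-|a_j|t+\cO(1)$ for $t\ge0$. So $W_0=(d_-/d_+)^p$ satisfies
\begin{equation}\label{eq:W2}
W_0(\bar\theta(t,\theta))\le Ce^{-pat}W_0(\theta)\qquad(t\ge0).
\end{equation}

Take smooth cut-offs $0\le\chi_j\le1$, independent of $\ve$, supported in disjoint intervals and equal to $1$ near $\theta_j$. On the support of $\chi_j$ put $y=(\theta-\theta_j)/\sqrt{\ve v_j}$, with $v_j=\sigma^2(\theta_j)/(2|a_j|)$. There $W\asymp(\sqrt\ve\langle y\rangle)^{p}$ for a sink and $W\asymp(\sqrt\ve\langle y\rangle)^{-p}$ for a source.

For $\alpha=(j,k)$, $k\ge0$, let $m_\alpha=k$ for a sink and $m_\alpha=k+1$ for a source, and $\mu_\alpha=m_\alpha|a_j|$. We use only the indices with $m_\alpha<p$. Let $H_k$ be the monic Hermite polynomials orthogonal for $\gamma$. For a sink, set
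\[
\phi_\alpha=\frac{h_*\chi_jH_k(y)\gamma(y)}{k!\sqrt{\ve v_j}},\qquad\ell_\alpha(u)=\int\chi_jH_k(y)\,u .
\]
For a source, move the factor $\gamma(y)$ from $\phi_\alpha$ to $\ell_\alpha$. With the upper sign for sinks and the lower sign for sources,
\begin{equation}\label{eq:phil}
\|\phi_\alpha\|_W\le C\ve^{\pm p/2},\qquad\ve^p\|\phi_\alpha\|_1=o(\ve^{\pm p/2}),\qquad|\ell_\alpha(u)|\le C\ve^{\mp p/2}\|u\|_W .
\end{equation}
Also $\ell_\alpha(\phi_\beta)=\delta_{\alpha\beta}+\cO(\ve^\infty)$. We change the $\phi_\alpha$ by $\cO(\ve^\infty)$ to make this exact. The operators $\Pi_\alpha=\phi_\alpha\otimes\ell_\alpha$ are then mutually annihilating projectors, uniformly bounded for $\|\cdot\|_*$.

\begin{prop}\label{prop:rank}
If $\ve\to0$ and $\ve n\to t\ge a^{-1}\ln2$, then, with $C$ independent of $t$,
\[
\limsup\Big\|\cL^n-\sum_\alpha e^{-\mu_\alpha t}\Pi_\alpha\Big\|_*\le Ce^{-pat}.
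\]
\end{prop}
\begin{proof}
\emph{Reduction to $\cG_n$.} Theorems \ref{thm:LY} and \ref{thm:LLT}, and \eqref{eq:restart} with $l=\lceil\ln^2\ve\rceil$, give
\begin{equation}\label{eq:weak}
\nl{E_nu}\le C_t\sqrt\ve\ln^2\ve\,\nl u+\cO(\ve^\infty)\|u\|_1 .
\end{equation}
Let $u$ be an atom supported in $|\theta-\theta_0|\le\ve$. Outside the window $|\theta-\bar\theta(\ve n,\theta_0)|\le\sqrt\ve|\ln\ve|$, both $\cL^nu$ and $\cG_nu$ have $L^1$ norm $\cO(\ve^\infty)\|u\|_1$. For $\cL^nu$ this follows from Lemma \ref{lem:LD} and the Cauchy--Schwarz inequality. Inside the window $W\le C_t|\ln\ve|^{2p}W(\theta_0)$, by \eqref{eq:W1} and because the flow is bi-Lipschitz and fixes the zeros. Summing over atoms, $\|E_nu\|_W=o(1)\|u\|_*$ for every $u$.

By Theorem \ref{thm:LY} and \eqref{eq:phil}, $\ve^p\|\cL^nu\|_1$ and $\ve^p\|\Pi_\alpha u\|_1$ are also $o(1)\|u\|_*$. It remains to bound $\cG_n-\sum e^{-\mu_\alpha t}\Pi_\alpha$ in the norm $\|\cdot\|_W$. This is at most the supremum over $\theta_0$ of
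\begin{equation}\label{eq:ker}
W(\theta_0)^{-1}\Big\|h_*g(\ve n,\theta_0;\cdot)-\sum_\alpha e^{-\mu_\alpha t}\ell_\alpha(\theta_0)\phi_\alpha\Big\|_W ,
\end{equation}
where $\ell_\alpha(\theta_0)$ is the value of the function defining $\ell_\alpha$. Let $\theta_0$ depend on $\ve$. After passing to a subsequence, one of two cases occurs.

\emph{The distance from $\theta_0$ to the zeros is $\gg\sqrt\ve$.} The same is then true of $\bar\theta(\ve n,\theta_0)$. By \eqref{eq:W1}, dominated convergence and \eqref{eq:W2}, the Gaussian term in \eqref{eq:ker} contributes at most $Ce^{-pat}+o(1)$. Each of the other terms is zero, or is bounded by $C\langle y\rangle^{k-p}$ (sink) or $C\langle y\rangle^{k+p}\gamma(y)$ (source), with $y=y(\theta_0)\to\infty$. So they tend to zero.

\emph{The coordinate $y(\theta_0)$ near some $\theta_j$ converges to $y_0\in\bR$.} Put $\eta=e^{-|a_j|t}\le1/2$ and recall Mehler's formula
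\[
M_\eta(y_0,y):=\gamma_{1-\eta^2}(y-\eta y_0)=\gamma(y)\sum_{k\ge0}\frac{\eta^k}{k!}H_k(y_0)H_k(y).
\]
By \eqref{eq:ode}, in the variable $y$ the Gaussian $g$ converges, with any polynomial weight, to $M_\eta(y_0,y)$ at a sink and to $\eta M_\eta(y,y_0)$ at a source. Let $R_q$ be $M_\eta$ minus the terms with $k<q$, and let $q=\lceil p\rceil$. It suffices to prove
\begin{equation}\label{eq:Mehler}
\int|R_q(y_0,y)|\langle y\rangle^pdy\le C\eta^p\langle y_0\rangle^p,\qquad\int\eta|R_{q-1}(y,y_0)|\langle y\rangle^{-p}dy\le C\eta^p\langle y_0\rangle^{-p}.
\end{equation}
Taylor's formula in $\eta$ gives $|R_l(y_0,y)|\le C_l(\eta\langle y_0\rangle)^le^{-|y|}$ whenever $\eta\langle y_0\rangle\le1$. This proves the first inequality when $\eta\langle y_0\rangle\le1$. Otherwise, $M_\eta$ and each subtracted term satisfy it separately.

In the second integral, the region $\eta\langle y\rangle\le1$ contributes at most
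\[
Ce^{-|y_0|}\eta^q\int_{\langle y\rangle\le1/\eta}\langle y\rangle^{q-1-p}dy\le C\eta^pe^{-|y_0|}.
\]
On the complementary region, each subtracted term contributes at most $C\eta^pe^{-|y_0|}$, because $k+1<p$. There $\langle y\rangle^{-p}\le C\eta^p\langle\eta y\rangle^{-p}$, so $M_\eta$ contributes at most $C\eta^p\int\gamma_{1-\eta^2}(y_0-w)\langle w\rangle^{-p}dw\le C\eta^p\langle y_0\rangle^{-p}$. This proves \eqref{eq:Mehler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Choose $p$ with $pa>K+1$. The resolvent of $\sum e^{-\mu_\alpha t}\Pi_\alpha$ is bounded by $C$ divided by the distance from its spectrum. Fix a large $T$, and let $\ve$ be small and $t=\ve n\in[T,2T]$. By Proposition \ref{prop:rank}, the spectrum of $\cL^n$ lies in the discs of radius $Ce^{-(K+1)t}$ about $0$ and the points $e^{-\mu_\alpha t}$. The discs corresponding to distinct values $\mu<K$ are disjoint and lie in $\{|\zeta|>e^{-Kt}\}$, while the others lie in $\{|\zeta|<e^{-Kt}\}$. By the continuity of spectral projectors under perturbation, each of the former contains as many eigenvalues as the multiplicity of $\mu$.

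So each eigenvalue $\nu$ in the statement has an associated $\mu$, determined by $|\nu|$, such that $w=\nu e^{\ve\mu}$ satisfies $w^n=1+\cO(e^{-T})$ for all $n\in[T/\ve,2T/\ve]$. Taking quotients, the same holds for $0\le n\le T/\ve-1$. This forces $|\log w|\le C\ve e^{-T}$, and $T$ is arbitrary.
\end{proof}

\subsection{The eigenvalues closest to one}
From now on $p<1$. The indices $\alpha$ are then just the sinks $j$, and $\ell_j(u)=\int\chi_ju$. By Theorem \ref{thm:res} there are exactly $N$ eigenvalues $e^{o(\ve)}$, and the rest of the spectrum lies in $|\nu|\le e^{-a\ve/2}$. In particular there are at most $N$ physical measures.

\begin{lem}\label{lem:cluster}
If $\cL u=\nu u$, $\nu=e^{o(\ve)}$ and $\nl u=1$, then
\[
\|u\|_*\le C\ve^{p/2},\qquad\Big\|u-\sum_j\ell_j(u)\phi_j\Big\|_{L^1}=o(1),\qquad|\nu-1|\le Ce^{-c/\ve}.
\]
\end{lem}
\begin{proof}
For each large $t$, Proposition \ref{prop:rank} gives $\|u-\sum\Pi_ju\|_*\le(Ce^{-pat}+o(1))\|u\|_*$. Since $\|\Pi_ju\|_*\le C\ve^{p/2}$, the first claim follows. So does the second, because $\nl\cdot\le C\ve^{-p/2}\|\cdot\|_*$ and $t$ is arbitrary.

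Let $\chi$ be the sum of the $\chi_j$ over the sinks, and $v=(1-\chi)u$. Fix $t$ large, so that the flow at time $t$ maps the support of each of these $\chi_j$ into the interior of $\{\chi_j=1\}$. With $n=\lfloor t/\ve\rfloor$,
\[
\nu^nv=(1-\chi)\cL^n(\chi u)+(1-\chi)\cL^nv .
\]
The first term is exponentially small in $L^1$ by Lemma \ref{lem:LD}, and it is bounded for $\|\cdot\|_2$. By interpolation, it is exponentially small for $\|\cdot\|_*$. As $W\ge c$ on the support of $v$, we have $\|\Pi_jv\|_*=o(1)\|v\|_*$. So the second term has norm at most $\frac12\|v\|_*$, if $t$ is large enough. Hence $\nl v\le Ce^{-c/\ve}$. Using Lemma \ref{lem:LD} again,
\[
\nu^n\ell_j(u)=\ell_j(\cL^n(\chi u))+\cO(e^{-c/\ve})=\ell_j(u)+\cO(e^{-c/\ve}).
\]
By the second claim, $|\ell_j(u)|\ge1/(2N)$ for some $j$. Since $n\log\nu=o(1)$, the third claim follows.
\end{proof}

\begin{proof}[The lower bound in Theorem \ref{thm:A}]
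By Lemma \ref{lem:cluster}, $g=\sI h$ gives mass at least $1/2$ to a set of length $C\sqrt\ve$. So $\|g\|_{L^2}^2\ge c\ve^{-1/2}$. The Fourier coefficients of $g$ are bounded by one, so $\|g\|^2_{L^2}\le2M+1+M^{-2s}\|g\|^2_{H^s}$ for every $M\ge1$. Take $M$ to be a small multiple of $\ve^{-1/2}$, and note that $\|g\|_{H^s}\le\|h\|_{H^s}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}(b)}
Uniqueness and the value of the gap follow from Theorem \ref{thm:res}. Call the sink $\theta_1$, and choose $p\in(\kappa/a,1)$. If $\int u=0$, then $|\ell_1(u)|=|\int(1-\chi_1)u|\le C\|u\|_W$, so $\|\Pi_1u\|_*=o(1)\|u\|_*$. Fix $t$ large and $n_1=\lfloor t/\ve\rfloor$. Proposition \ref{prop:rank} gives $\|\cL^{n_1}u\|_*\le e^{-\kappa t}\|u\|_*$ for all such $u$.

Let $h$ be the density of $\mu_\ve$, and let $u=A-h\int A$ or $u=Ah-h\int Ah$, according to $\mathfrak m$. Since $p<1$, we have $\int W\le C$. With Lemma \ref{lem:cluster}, this gives $\|u\|_*\le C\|A\|_{\cC^1}$. We must estimate $\int B\,\cL^nu$, and may assume $n\ge n_1$. Write $n=jn_1+n'$ with $n_1\le n'<2n_1$. Then $v=\cL^{jn_1}u$ satisfies $\|v\|_*\le Ce^{-\kappa\ve n}\|A\|_{\cC^1}$.

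Put $\bar B=\sI(Bh_*)$. Since $\int v=0$ and $\int(B-\bar B)\cG_{n'}v=0$,
\[
\int B\,\cL^{n'}v=\int(\bar B-\bar B(\theta_1))\cL^{n'}v+\int(B-\bar B)E_{n'}v .
\]
We have $|\bar B-\bar B(\theta_1)|\le C\|B\|_{\cC^1}W$, and $\|\cL^{n'}v\|_W\le C\|v\|_*$ by Proposition \ref{prop:rank}. By \eqref{eq:weak},
\[
\nl{E_{n'}v}\le C\ve^{(1-p)/2}\ln^2\ve\,\|v\|_*\le C\|v\|_* .
\]
This proves \eqref{eq:doc}.\qed

\subsection{Proof of Theorem \ref{thm:B}(c)}
The bounds on the number of physical measures and on $\gap$ from above follow from Theorem \ref{thm:res} and Lemma \ref{lem:cluster}. Suppose now that $\theta_*$ is accessible. We first prove:

\smallskip
$(\star)$ \emph{For each sink $\theta_j$, every point with $|\theta-\theta_*|\le\ve$ has a preimage under some $F_\ve^k$, $k\le C/\ve$, with $|\theta-\theta_j|\le C\ve$.}
\smallskip

Say the arc from $\theta_j$ to $\theta_*$ is positively oriented, and take $\theta$ in it. Some Birkhoff sum of $\omega_\theta$ of length $m$ is at least $cm$. Since inverse branches contract, every $x$ has an $f_\theta^m$-preimage whose Birkhoff sum is at least $cm-C\ge2$, if $m$ is large. This persists, with $1$ in place of $2$, for nearby $\theta$ and small $\ve$. By compactness, every point over a neighbourhood of the arc has a preimage, under a bounded iterate, whose slow coordinate is smaller by an amount in $[\ve,C\ve]$. Iterating proves $(\star)$.

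Let $u$ be as in Lemma \ref{lem:cluster}, with $\int u=0$. Let $n=\cO(1/\ve)$ be the bound on $k$ in $(\star)$, and $M=\max_\vartheta\nl{\operatorname{Re}(e^{i\vartheta}u)}\in[\frac12,1]$. Choose $w=\operatorname{Re}(e^{i\vartheta}u)$ with $\nl{\cL^nw}=|\nu|^nM$. Then $\frac14\le\nl w\le M$ and $\int w=0$. By Lemma \ref{lem:cluster} there are sinks $i,j$ with $\ell_i(w)\ge c$ and $\ell_j(w)\le-c$.

By Theorem \ref{thm:eig}, $\sqrt\ve\,u$ is uniformly Lipschitz in $(x,\theta/\sqrt\ve)$. So the $L^1$ approximation of Lemma \ref{lem:cluster} holds uniformly, up to $o(\ve^{-1/2})$, on the bands of width $C\ve$ around the sinks. Since $\nu^l=1+o(1)$ for $l\le n$, we get $\cL^lw\ge1$ on the band around $\theta_i$ and $\cL^lw\le-1$ on the band around $\theta_j$, for all $l\le n$.

Let $w^\pm$ be the positive and negative parts of $w$. Then $\cL^nw^\pm\ge\cL^k((\cL^{n-k}w)^\pm)$, and $\det dF_\ve^k\le e^{C/\ve}$. By $(\star)$, both $\cL^nw^+$ and $\cL^nw^-$ are at least $e^{-C/\ve}$ on $\{|\theta-\theta_*|\le\ve\}$. Hence $|\nu|^nM=\nl{\cL^nw}\le M-\ve e^{-C/\ve}$. This gives $\gap\ge e^{-C/\ve}$ for a larger $C$. In particular the eigenvalue $1$ is simple.\qed

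\section{Averaged fields without zeros}\label{sec:rot}
We prove Theorem \ref{thm:B}(a). After a reflection we may assume $\bo>0$. Let $\Psi$ be a $\cC^3$ circle diffeomorphism with $\Psi'=1/(\tau\bo)$. Set $\mathbf e_k=e^{2\pi ik\Psi}$, $\hat u(k)=\int\mathbf e_ku$ and
\[
\cH_{t,\vartheta}u=h_*\Psi'\sum_{k\in\mathbb Z}e^{ik\vartheta-\Lambda k^2t}\,\hat u(k)\,\mathbf e_{-k}.
\]
In the coordinate $\Psi$ this is a heat flow followed by a rotation, so it contracts $L^1$. The next lemma follows the Fourier coefficients for arbitrarily long times.

\begin{lem}\label{lem:modes}
There is $\vartheta_\ve\in\bR$ with the following property. If $\|u\|_3\le1$ and $v=\cL^lu$ with $l\ge2n_\ve$, then for all $n\ge0$ and $k\in\mathbb Z$
\[
\big|\widehat{\cL^nv}(k)-\lambda_k^n\hat v(k)\big|\le C(\sqrt\ve+\ve k^2),\qquad\lambda_k=e^{ik\vartheta_\ve-\Lambda k^2\ve^2}.
\]
\end{lem}
\begin{proof}
Only $1\le|k|\le\ve^{-1/2}$ needs a proof. Let $g=\sI v$ and $U=U(v)$, as in \eqref{eq:U}. Proposition \ref{prop:smooth}, \eqref{eq:aper} and Theorem \ref{thm:LY} give $\|v\|_3\le C$ and $\|Dv\|_2+\|v-\cL v\|_2\le C\sqrt\ve$. The identity \eqref{eq:comm} has the same form for each $\cL_{t\ve}$. With \eqref{eq:deps}, it gives $\|DU\|_2+\|U-\cL_0(\omega v)\|_2\le C\sqrt\ve$. Since $v-Pv=\cR(v-\cL v-DU)$,
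\begin{equation}\label{eq:prep}
[v-h_*g]_2+[U-g\,\cL_0(\omega h_*)]_2\le C\sqrt\ve .
\end{equation}

Define $q(w)=\sI(\omega\cR w)$ and $q_1(w)=\sI(\pt\omega\,\cR w+\omega\cR'w)$. Then
\[
q(w)-q(\cL_0w)=\sI(\hat\omega w),\qquad\pt q(w)=q(\pt w)+q_1(w),
\]
and both $q(w)$ and $q_1(w)$ are $\cO([w]_2)$ in $L^1$. For $\vf=\vf(\theta)$, put $\ell_\vf(w)=\int\vf w+\ve\int\vf'q(w)$. By \eqref{eq:U} and an integration by parts,
\[
\ell_\vf(\cL v)-\ell_\vf(v)=\int\big[\vf(\theta+\ve\omega)-\vf-\ve\hat\omega\vf'\big]v+\ve^2\int\big[\vf''q(U)+\vf'q_1(U)\big].
\]
Let $r_\vf$ be the supremum of the remainder in the second order Taylor expansion of $\vf(\theta+\ve\omega)$. The function $b_0=q_1(\cL_0(\omega h_*))$ is $\cC^1$, by Lemma \ref{lem:fibre} and the identity for $\pt q$. Using \eqref{eq:prep} and \eqref{eq:GK}, we obtain
\begin{equation}\label{eq:gen}
\begin{split}
\ell_\vf(\cL v)-\ell_\vf(v)&=\int g\,\mathcal A\vf+\cO(r_\vf+\ve^{5/2}\|\vf\|_{\cC^2}),\\
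\mathcal A\vf&=\ve\bo\vf'+\ve^2\big(\tfrac12(\sigma^2+\bo^2)\vf''+b_0\vf'\big).
\end{split}
\end{equation}
Moreover $\ell_\vf(v)=\int\vf g+\cO(\ve^{3/2}\|\vf\|_{\cC^1})$, because $q(v)=q(v-h_*g)$.

Put $\beta_1=\frac12(\sigma^2+\bo^2)\Psi''+b_0\Psi'$ and $\beta_2=\frac12\sigma^2\Psi'^2$, and let $\bar\beta_i=\int\beta_i\,d\Psi$. Note that $4\pi^2\bar\beta_2=\Lambda$. The equations $\bo\psi_1'=\bar\beta_1-\beta_1$ and $\bo\psi_2'=\beta_2-\bar\beta_2$ have periodic $\cC^2$ solutions. With $\xi=2\pi k$, take
\[
\vf=\mathbf e_k\big(1+\ve(i\xi\psi_1+\xi^2\psi_2)\big),\qquad\vartheta_\ve=2\pi(\ve/\tau+\ve^2\bar\beta_1).
\]
Then $\|\vf\|_{\cC^j}\le C|k|^j$ for $j\le2$. Since $\|\mathbf e_k\|_{\cC^3}\le C|k|^3$ and $\|\vf-\mathbf e_k\|_{\cC^2}\le C\ve k^4$, we have $r_\vf\le C\ve^3k^4$. By the choice of the $\psi_i$,
\[
\mathcal A\vf=\Big(\frac{i\ve\xi}\tau-\frac{\ve^2\xi^2}{2\tau^2}+i\ve^2\xi\bar\beta_1-\ve^2\xi^2\bar\beta_2\Big)\vf+\cO(\ve^3k^4)=(\lambda_k-1)\vf+\cO(\ve^3k^4).
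\]
As $|\lambda_k-1|\le C\ve|k|$, equation \eqref{eq:gen} becomes
\[
\ell_\vf(\cL v)=\lambda_k\ell_\vf(v)+\cO(\ve^{5/2}k^2+\ve^3k^4).
\]
This applies to all the iterates of $v$. To conclude, sum the errors using $1-|\lambda_k|\ge c\ve^2k^2$, and note that $\ell_\vf(v)=\hat v(k)+\cO(\ve k^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(a)]
Let $n_1=\lfloor\tau/\ve\rfloor$ and $\mathcal K=\cH_{\ve\tau,0}$. Solving \eqref{eq:ode} gives $\bar\theta(\tau,\theta)=\theta$ modulo one and $\Psi'^2\Sigma(\tau,\cdot)=\tau\Lambda/(2\pi^2)$. A Gaussian of variance $\asymp\ve$ changes by $\cO(\sqrt\ve)$ in $L^1$ when $\Psi$ is replaced by its linearization at the mean. So Theorem \ref{thm:LLT} gives $\nl{\cL^{n_1}u-\mathcal Ku}\le C\sqrt\ve\|u\|_1$. With $j=\lfloor\ve^{-1/3}\rfloor$, a telescopic sum and Theorem \ref{thm:LY} yield
\begin{equation}\label{eq:Kj}
\nl{\cL^{jn_1}u-\mathcal K^ju}\le C\ve^{1/6}\|u\|_1 .
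\end{equation}

Suppose that $\ve^2n\to t>0$, and write $n=n'+2jn_1$ and $\vartheta=n'\vartheta_\ve$. Let $\|u\|_3\le1$ and $v=\cL^{jn_1}u$. By Lemma \ref{lem:modes} and Parseval's identity,
\[
\nl{\mathcal K^j(\cL^{n'}v-\cH_{\ve^2n',\vartheta}v)}^2\le C\sum_ke^{-c\ve^{2/3}k^2}(\ve+\ve^2k^4)\le C\ve^{1/3}.
\]
Applying \eqref{eq:Kj} to the first and to the last $jn_1$ steps, we get $\nl{\cL^nu-\cH_{t,\vartheta}u}=o(1)\|u\|_3$. Mollification in $(x,z)$ at scale $\delta$ changes $u$ by at most $C\delta\|u\|_1$ in $L^1$, and the result has $\|\cdot\|_3$ norm at most $C\delta^{-2}\|u\|_1$. Hence
\[
\nl{\cL^nu-\cH_{t,\vartheta}u}=o(1)\|u\|_1 .
\]
Now use the norm $\nl u+\delta_\ve\|u\|_1$, with $\delta_\ve\to0$ slowly enough. By Theorem \ref{thm:LY} and the bound $\|\cH_{t,\vartheta}u\|_1\le C_t\nl u$, the difference $\cL^n-\cH_{t,\vartheta}$ tends to zero in the corresponding operator norm.

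The non-zero eigenvalues of $\cH_{t,\vartheta}$ are $e^{ik\vartheta-\Lambda k^2t}$. At a fixed distance from its spectrum, its resolvent is bounded uniformly in $\ve$ and $\vartheta$. So, on functions with zero integral, the spectral radius of $\cL^n$ tends to $e^{-\Lambda t}$. This gives uniqueness and the value of $\gap$. On the same functions and for $t\ge1$, the norm of $\cL^n$ is at most $Ce^{-\Lambda t}+o(1)$, with $C$ independent of $t$. For a fixed large $t$ this is less than $e^{-\kappa t}$. Iterating, and using $\|h\|_1\le C$, gives the bound on $\cL^nA-h\int A$.
\end{proof}

\end{document}
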